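\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\sign}{\operatorname{sign}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Universality of the singularity for the fractional Euler-Alignment system in 1D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the singularity that forms at a vacuum point of the equation $\pa_tu+(u\Lambda^{\alpha-1}Hu)_x=0$, which is both a reduction of the fractional Euler-Alignment system and the 1D porous medium equation with fractional pressure. For every $0<\alpha<2$ we prove that, up to scaling, there is exactly one self-similar blow-up profile with a quadratic zero in a natural monotone class. Its exponent $\gamma=\gamma(\alpha)$ is a nonlinear eigenvalue. All even periodic data with a zero at the origin and a nonincreasing compression rate, such as $1-\cos x$, blow up in finite time and converge to this profile. At the singular time the density has a cusp $c|x|^{\gamma}$. The data need not be large or close to the profile.
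\end{abstract}

\section{Introduction}

In one space dimension, the Euler-Alignment system for a density $u\geq0$ and a velocity $v$ reads
\begin{align}\label{EA}
\pa_tu+(uv)_x=0,\qquad \pa_tv+vv_x=\int_\R\psi(|x-y|)(v(y)-v(x))u(y)\,dy.
\end{align}
It is the hydrodynamic description \cite{HT} of the Cucker-Smale model of flocking \cite{CS}. We take the influence function $\psi(|x|)=c_\alpha|x|^{-1-\alpha}$ with $0<\alpha<2$, that is, the kernel of $\Lambda^\alpha=(-\pa_x^2)^{\alpha/2}$.

Periodic solutions with positive density are smooth for all time, by the work of Do, Kiselev, Ryzhik and Tan \cite{DKRT} and of Shvydkoy and Tadmor \cite{ST}. These authors observed that $G=v_x-\Lambda^\alpha u$ satisfies $\pa_tG+(vG)_x=0$. Hence the condition $G=0$ is preserved, and under it \eqref{EA} becomes
\begin{align}\label{cht}
\pa_tu+(uv)_x=0,\qquad v=\Lambda^{\alpha-1}Hu,\qquad u(x,0)=u_0(x),
\end{align}
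where $H$ is the Hilbert transform. Equation \eqref{cht} is also the dislocation model of Biler, Karch and Monneau \cite{BKM} and the 1D case of the nonlocal porous medium equation of Caffarelli and V\'azquez \cite{CV}. Its weak solutions are H\"older continuous, with an unspecified exponent (see \cite{CSV}).

Vacuum destroys smoothness. Tan \cite{T} found periodic solutions of \eqref{cht} whose $C^1$ norm is not bounded uniformly in time. Arnaiz and Castro \cite{AC} proved blow-up in finite time for even data vanishing at the origin: on the line for $1<\alpha<2$, and on the circle for $0<\alpha<1$ under a monotonicity and a size condition. Their proof rests on a differential inequality for $\int_0^\infty x^{-1-\alpha}u\,dx$ and does not describe the singularity. To our knowledge, such a description was available only for $\alpha=1$, where \eqref{cht} can be solved explicitly. In this paper we give it for all $0<\alpha<2$.

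For an even solution we define the mass function and the compression rate by
\begin{align*}
m(x,t)=\int_0^xu(y,t)\,dy,\qquad \zeta(x,t)=-\frac{v(x,t)}{x}=-\frac{\Lambda^\alpha m(x,t)}{x}.
\end{align*}
Equation \eqref{cht} has two scaling symmetries, so scaling does not fix the exponent of a self-similar solution. Given $0<\gamma<\alpha$, put $\lambda=1/(\alpha-\gamma)$. The function $(T-t)^{\gamma\lambda}U(x/(T-t)^\lambda)$ solves \eqref{cht} if
\begin{align}\label{profile}
(\lambda-Z)\,yU=\lambda(1+\gamma)M,\qquad\text{where}\quad M(y)=\int_0^yU,\quad Z=-\frac{\Lambda^\alpha M}{y}.
\end{align}
We call a solution $(\gamma,U)$ of \eqref{profile} \emph{admissible} if $U$ is even, is positive and smooth on $(0,\infty)$, and satisfies:
\begin{enumerate}
\item[P1] $U(y)$ is comparable to $y^2$ near $0$, and $y^{-\gamma}U(y)$ has a finite positive limit as $y\to\infty$.
\item[P2] $-2Z\leq yZ'<0$ on $(0,\infty)$, and $\limsup_{y\to0}Z'(y)/y<0$.
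\end{enumerate}
On the circle $\T=\R/2\pi\mathbb Z$ we consider the following conditions on the initial data:
\begin{enumerate}
\item[H1] $u_0\in C^\infty(\T)$, $u_0\geq0$ and $u_0\not\equiv0$.
\item[H2] $u_0$ is even and $u_0(0)=0$.
\item[H3] $\zeta(x,0)$ is nonincreasing on $(0,\pi)$.
\end{enumerate}
These data form a convex cone. It contains $1-\cos x$, for which $\zeta=\sin x/x$ whatever the value of $\alpha$. It also contains every smooth datum satisfying H2 that is close to $1-\cos x$ in $C^5$.

We prove the following theorems.

\begin{thm}\label{thmprofile}
For every $0<\alpha<2$ there is exactly one admissible solution $(\gamma,U)$ of \eqref{profile} with $y^{-\gamma}U(y)\to1$ as $y\to\infty$. Its exponent $\gamma=\gamma(\alpha)\in(0,\alpha)$ satisfies $\gamma\geq\alpha-1$, and $\gamma(1)=\frac12$.
\end{thm}

\begin{thm}\label{thmperiodic}
Let $0<\alpha<2$, let $(\gamma,U)$ be as in theorem \ref{thmprofile}, and let $u_0$ satisfy H1, H2 and H3. Then the solution of \eqref{cht} blows up at a finite time $T$, and it is smooth up to time $T$ on $\T\setminus\{0\}$. There are $c_*>0$ and $\epsilon>0$ such that
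\begin{align}
(T-t)\,v_x(0,t)&\to-\frac{2-\gamma}{3(\alpha-\gamma)}&&\text{as }t\to T^-,\label{rate}\\
u(x,t)&=(1+o(1))\,c_*\big(c_*(T-t)\big)^{\gamma\lambda}\,U\Big(\frac{x}{(c_*(T-t))^\lambda}\Big)&&\text{as }(x,t)\to(0,T^-),\label{conv}\\
u(x,T)&=c_*|x|^\gamma\big(1+O(|x|^\epsilon)\big)&&\text{as }x\to0.\label{cusp}
\end{align}
Moreover $\|v_x(\cdot,t)\|_{L^\infty}=|v_x(0,t)|$ for $t$ near $T$.
\end{thm}

Thus, to leading order, the singularity depends on the data only through the two numbers $T$ and $c_*$. Theorem \ref{thmperiodic} follows from a local statement, which also holds on the line.

\begin{thm}\label{thmlocal}
Let $0<\alpha<2$ and $T<\infty$. Let $u\geq0$ be an even solution of \eqref{cht} on $\T$ or $\R$ that belongs to $C([0,T);H^n)$ for every $n$, with $u_0(0)=0<u_0''(0)$. Assume that $\zeta(0,t)$ is unbounded, and that $\zeta_x\leq0$ in $(0,\delta_0)\times(T-\delta_0,T)$ for some $\delta_0>0$. Then \eqref{rate}, \eqref{conv} and \eqref{cusp} hold.
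\end{thm}

Self-similar singularities of other nonlocal 1D models have been obtained by perturbing explicit solutions \cite{EGM}, with computer assistance \cite{CHH}, and by fixed point arguments in classes of monotone functions \cite{HQWW,HQSW}. See also \cite{KKS} for cusp formation in another class of nonlocal transport equations. Our results are closer in spirit to those on hole filling for the classical porous medium equation, where Aronson and Graveleau \cite{AG} found a profile with an anomalous exponent and Angenent and Aronson \cite{AA} proved its universality among radial solutions. Those works use a phase plane and Sturm's intersection principle, and neither is available for $\Lambda^\alpha$. Our substitute is a maximum principle for a scale-invariant quantity $r$, which is constant on self-similar solutions (lemma \ref{lemr}).

We introduce $r$ in section \ref{alpha1}, and in section \ref{near} we show that it has a limit at the singular point. Theorems \ref{thmprofile} and \ref{thmlocal} are proved in section \ref{selfsim}, and theorem \ref{thmperiodic} in section \ref{periodic}.

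\section{The case $\alpha=1$}\label{alpha1}

For $\alpha=1$, singularities were found by Chae, C\'ordoba, C\'ordoba and Fontelos \cite{CCCF} and by Castro and C\'ordoba \cite{CC}. In this case \eqref{cht} describes free convolution with the semicircle law \cite{B}. The singularities that arise from interior zeros were computed in that language by Claeys, Kuijlaars, Liechty and Wang \cite{CKLW}. We recall the relevant solution because it suggests the general proof.

The function $f=u+iHu$ solves the complex Burgers equation $f_t=iff_x$. One solution, analytic in the upper half plane, is
\begin{align*}
f=\tfrac12\Big(\sqrt{(T-t)^2-4ix}-(T-t)\Big).
\end{align*}
It is self-similar with $\gamma=\frac12$ and $\lambda=2$. Taking real and imaginary parts in $f^2+f=-iy$ gives
\begin{align*}
Z=\frac1{1+2U},\qquad yZ=\sqrt{U+U^2},
\end{align*}
from which P1 and P2 follow.

Now put $s=m/(xu)$ and consider the plane curve $x\mapsto(\zeta,s)$. For the solution above it is the segment $s=\frac23-\frac13(T-t)\zeta$. For any $\alpha$, equation \eqref{profile} says that this curve lies on a line meeting the axis $\zeta=0$ at height $1/(1+\gamma)$. For a general solution we therefore study the slope and the intercept of the tangent line,
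\begin{align}\label{defr}
\varphi=\frac{s_x}{\zeta_x},\qquad r=s-\zeta\varphi.
\end{align}
We will show that the curve straightens as the singularity forms.

\section{The case $0<\alpha<2$ near the singular point}\label{near}

We work on $x\geq0$ and write $D=\pa_t+v\pa_x$. Trajectories are the integral curves of $v$. The constants $c$, $C$, $\eta>0$, and those implicit in $\lesssim$ and $\approx$, may depend on $\alpha$ and on the solution. They do not depend on the point or on the scale under consideration.

\subsection{Basic facts}

In this subsection $u\geq0$ is any smooth even solution with $u_0(0)=0$.

For an odd function $Y$ of growth $O(y^p)$ with $p<1+\alpha$, let $\A Y=-x^{-1}\Lambda^\alpha Y$. The kernel of $\A$ on the half line is
\begin{align}\label{kernel}
k(x,y)=\frac{c_\alpha}x\Big(\frac1{|x-y|^{1+\alpha}}-\frac1{(x+y)^{1+\alpha}}\Big)=
\begin{cases}\sum_{j\geq0}a_jx^{2j}y^{-2-\alpha-2j},&x<y,\\ \sum_{j\geq0}a_jy^{2j+1}x^{-3-\alpha-2j},&y<x,\end{cases}
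\end{align}
with all $a_j>0$. In particular
\begin{align}\label{signs}
k_x/x\geq2a_1y^{-4-\alpha}\quad\text{for }y>x,\qquad xk_x\leq-(3+\alpha)k<0\quad\text{for }y<x.
\end{align}
If $Y$ is smooth near $x>0$ and $Y(x)=Y'(x)=0$, then, in the sense of principal values,
\begin{align}\label{rep}
\A Y(x)=\int_0^\infty kY\,dy,\qquad \frac{(\A Y)'(x)}{x}=\int_0^\infty\frac{k_x}{x}\,Y\,dy.
\end{align}
The same formulas hold at $x=0$ if $Y$ is smooth and $Y=O(y^5)$. For the first one, $Y=O(y^3)$ suffices.

For $0\leq p<1+\alpha$ we have $\A(y^p)=\kappa(p)x^{p-1-\alpha}$, and $\kappa(1)=0$. Applying \eqref{kernel} to $y^p-y$ and substituting $y\to1/y$ on $(0,1)$ gives
\begin{align}\label{kappa}
\kappa(p)=\int_1^\infty k(1,y)(y^p-y)(1-y^{\alpha-2-p})\,dy.
\end{align}
Hence $\kappa$ is continuous and has the sign of $p-1$.

We have $Dm=0$, that is, $m_t=xu\zeta$. Since $\A$ is homogeneous of degree $-1-\alpha$,
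\begin{align}\label{three}
\A m=\zeta,\qquad \A(yu)=x\zeta_x+(1+\alpha)\zeta,\qquad \A(yu\zeta)=\zeta_t.
\end{align}

The maximum principle gives $0\leq u\leq\|u_0\|_{L^\infty}$. There is also a one-sided bound of Aronson-B\'enilan type \cite{AB}. Differentiating $v_t=-\Lambda^\alpha(uv)$ and subtracting from $v$ its tangent line at $x$, we find
\begin{align*}
Dv_x+(1+\alpha)v_x^2=(1+\alpha)c_\alpha\int_\R\Big(\frac{v(y)-v(x)}{y-x}-v_x(x)\Big)\frac{u(y)\,dy}{|x-y|^{1+\alpha}}.
\end{align*}
The right side is nonpositive at a maximum of $v_x$. Therefore, for some $C_0\geq1$,
\begin{align}\label{AB}
v_x\leq C_0,\qquad \zeta\geq-C_0,\qquad x\zeta_x\geq-\zeta-C_0,\qquad Du\geq-C_0u.
\end{align}

We will often average. Let $\chi\geq0$ be smooth and supported in $(1,2)$, with $\int y\chi=1$, and put $\tilde f(x)=\int f(xy)\,y\chi(y)\,dy$. Let $P=-\Lambda^\alpha\chi$, where $\chi$ is extended as an odd function. Then
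\begin{align}\label{aver}
\widetilde{\A Y}(x)=x^{-1-\alpha}\int_0^\infty Y(xy)P(y)\,dy.
\end{align}
Outside $(1,2)$ we have $P(y)=\int zk(z,y)\chi(z)\,dz\geq0$. Thus $P=O(y)$ near $0$, and for large $y$
\begin{align}\label{Pexp}
P(y)=a_0y^{-2-\alpha}+a_1\Big(\int z^3\chi\Big)y^{-4-\alpha}+O(y^{-6-\alpha}).
\end{align}
By \eqref{AB}, $y\zeta(xy)\geq\zeta(x)-C_0$ for $1\leq y\leq2$. Together with \eqref{aver} this yields
\begin{align}\label{far}
\zeta(x)\leq2\tilde\zeta(x)_++C_0\lesssim1+x^{-\alpha}.
\end{align}

Finally, we need interior regularity where the density is positive.

\begin{lemma}\label{reg}
Let $I'\Subset I$ be bounded intervals. Suppose that on $I\times[t_0-1,t_0]$
\begin{align*}
B^{-1}\leq u\leq B,\qquad |v|+|v_x|\leq B,\qquad \int_\R\frac{u(y,t)\,dy}{(1+|y|)^{1+\alpha}}\leq B.
\end{align*}
Then each $x$-derivative of $u$, $u_t$ and $v$ is bounded on $I'\times[t_0-\frac12,t_0]$ in terms of its order and of $\alpha,B,I,I'$.
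\end{lemma}

\begin{proof}
We use the following Schauder estimate, a case of the main theorem of \cite{MP}. If $0<\beta<1$, $a\in L^\infty_tC^\beta$, $\inf a>0$, and $f_t+a\Lambda^\alpha f=F$ with zero initial value, then $\|f\|_{L^\infty_tC^{\alpha+\beta}}\lesssim\|F\|_{L^\infty_tC^\beta}$.

Since $\Lambda^\alpha u=v_x$ is bounded, $u$ is locally bounded in $C^\beta$ for every $\beta<\alpha$. On short time intervals we use the coordinate $z=m(x,t)$, with inverse $X$, and the unknown $\varrho=X_z=1/u$. The equation becomes
\begin{align*}
\varrho_t=c_\alpha\int\frac{\varrho(z')-\varrho(z)}{|X(z')-X(z)|^{1+\alpha}}\,dz'+F_0.
\end{align*}
The integral is over a fixed interval, and the contribution $F_0$ of the distant points is as regular as $\varrho$. The kernel equals $a(z,z')|z-z'|^{-1-\alpha}$, where $a$ is the power $-1-\alpha$ of the mean of $\varrho$ over $[z,z']$.

After a cutoff we thus have $\varrho_t+\varrho^{-1-\alpha}\Lambda^\alpha\varrho=F$. Here $F$ consists of $F_0$, the terms produced by the cutoff, and
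\begin{align*}
c_\alpha\int\big(a(z,z')-a(z,z)\big)\big(\varrho(z')-\varrho(z)\big)|z-z'|^{-1-\alpha}dz'.
\end{align*}
This integrand is a product of two increments. Consequently, if $\varrho\in C^\beta$ with $\beta>\alpha/2$, then $F\in C^{\beta'}$ for all $\beta'<\beta-\alpha+\min(\alpha,\beta,1)$. The Schauder estimate, applied to the equation and to its derivatives, therefore gains a fixed amount of regularity on a smaller cylinder. Iterating proves the lemma.
\end{proof}

\subsection{The size of the solution}

In the rest of section \ref{near}, $u$ satisfies the hypotheses of theorem \ref{thmlocal}. Put
\begin{align*}
\tau=T-t,\qquad L(t)=\zeta(0,t),\qquad b(t)=\lim_{x\to0}\frac{m(x,t)}{x^3}.
\end{align*}
Then $L>0$, and $m_t=xu\zeta$ gives $b'=3Lb$. We define the width $\ell(t)$ of the singular region by $b\ell^{2-\alpha}=L$.

\begin{lemma}\label{size}
For $t$ near $T$ we have $L\approx1/\tau$, and $\ell$ decreases to $0$. Define $\tau_*(x)$ by $\ell(T-\tau_*(x))=x$, and let $d=\tau+\tau_*(x)$. Then, near $(0,T)$,
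\begin{gather}
(y/x)^\eta\leq\tau_*(y)/\tau_*(x)\leq(y/x)^3\quad\text{for }x\leq y,\label{taustar}\\
\zeta\approx\frac1d,\qquad 0\leq-x\zeta_x\leq2\zeta,\qquad u\approx\frac mx\approx\frac{x^\alpha}{d}\min\Big(1,\frac x\ell\Big)^{2-\alpha},\label{bounds}\\
L-\zeta\lesssim L\,(x/\ell)^{2-\alpha}\quad\text{for }x\leq\ell.\label{core}
\end{gather}
\end{lemma}

\begin{proof}
We use the quantities
\begin{align*}
g=\frac{m}{x^{1+\alpha}},\qquad \LL(x)=a_0\int_x^\infty g\,\frac{dy}y,\qquad d\mu=a_0\frac{u\,dy}{y^{1+\alpha}},\qquad \theta(x)=\mu(0,x).
\end{align*}
By \eqref{rep}, \eqref{three} and integration by parts,
\begin{align}\label{ident}
L=\LL(0),\qquad (1+\alpha)\LL(x)=\mu(x,\infty)+a_0g,\qquad \theta=a_0g+(1+\alpha)(L-\LL),\qquad L'=\int\zeta\,d\mu.
\end{align}
Up to a constant factor, $L$ is the functional used in \cite{AC}.

\emph{Step 1: doubling.} Let $\delta_1=\delta_0/4$. By \eqref{AB} and \eqref{far} we can take $t_1$ so close to $T$ that a trajectory which visits $(0,2\delta_1]$ during $[t_1,T)$ lies in $(0,3\delta_1]$ throughout $[t_1,T)$. Because $\zeta_x\leq0$ there, the ratio $X'/X$ of two such trajectories $X<X'$ is nondecreasing. For the same reason $D(xu/m)=x\zeta_x\,xu/m\leq0$.

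At time $t_1$ we have $m\approx x^3$ on $(0,\delta_0]$, and $m$ is constant along trajectories. Also $m\lesssim x$ everywhere, and $m\gtrsim x^3$ on $(0,\delta_0]$ by \eqref{AB}. Hence
\begin{align}\label{doub}
m(y)\lesssim(y/x)^3m(x),\qquad xu(x)\lesssim m(x)\qquad\text{for }x\leq2\delta_1,\ y\geq x.
\end{align}
Then \eqref{aver} and \eqref{Pexp} give
\begin{align*}
|\tilde\zeta(x)-\LL(x)|\lesssim\int_0^\infty g(xy)\min(y^{3+\alpha},y^{-2})\,\frac{dy}y\lesssim g(x).
\end{align*}
Since $\tilde\zeta(x)\leq\zeta(x)\leq\tilde\zeta(x/2)$, we obtain
\begin{align}\label{zetaL}
|\zeta-\LL|\lesssim g,\qquad 0\leq L-\zeta\lesssim\theta\qquad\text{for }x\leq\delta_1.
\end{align}

\emph{Step 2: the rate.} Suppose that $L$ is large. Then $\zeta\leq L$ everywhere by \eqref{far}. The measure $\mu$ has mass $(1+\alpha)L$, while $\mu(\delta_1,\infty)\lesssim1$. For a small fixed $\ep$, choose $x_1\leq\delta_1$ with $\theta(x_1)=\ep L$. By \eqref{zetaL}, $\zeta\geq L/2$ on $(0,x_1)$. So $L'\geq\ep L^2/2-CL$.

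Next choose $x_2\leq\delta_1$ with $\zeta(x_2)=L/2$. Integration by parts in \eqref{aver} gives
\begin{align*}
\tilde\zeta(x)=x^{-\alpha}\int_0^\infty u(xy)\bar P(y)\,dy,\qquad \bar P(y)=\int_y^\infty P.
\end{align*}
We have $\bar P(0)=\kappa(0)\int y^{-\alpha}\chi<0$, and $\bar P$ decreases on $(0,1)$. Thus $\tilde\zeta(x)\lesssim\mu(x,\infty)$, and \eqref{far} shows that $\mu(x_2,\infty)\gtrsim L$. Since $\zeta\leq L/2$ beyond $x_2$, we conclude that
\begin{align}\label{ric}
cL^2\leq L'\leq(1+\alpha-c)L^2.
\end{align}
As $L$ is unbounded, \eqref{ric} holds on $[t_1,T)$ after increasing $t_1$, and $1/(3\tau)\leq L\leq C/\tau$. The identity $(2-\alpha)\ell'/\ell=L'/L-3L$ now gives $-CL\leq\ell'/\ell\leq-L$. This proves \eqref{taustar}.

\emph{Step 3: the region $x\leq\ell$.} Along a trajectory, $D\theta=(1+\alpha)\int_0^x\zeta\,d\mu\geq(1+\alpha)\zeta\theta$. By \eqref{zetaL} and \eqref{ric}, after reducing $\ep$,
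\begin{align*}
D(\theta/L)\geq c\,\theta\qquad\text{wherever }\theta\leq\ep L.
\end{align*}
So if $\theta\leq\ep L$ at $(x,t)$, the same holds at all earlier times along the trajectory, and on it $\int_{t_1}^t(L-\zeta)\lesssim\int_{t_1}^t\theta\lesssim1$. Since $D\log(m/(bx^3))=-3(L-\zeta)$, we get $m\approx bx^3$ on $(0,x_1]$. Then $\theta\approx L(x/\ell)^{2-\alpha}$ there, so $x_1\approx\ell$. With \eqref{doub} this gives
\begin{align*}
g\approx\theta\approx L(x/\ell)^{2-\alpha}\qquad\text{for }x\leq\ell,
\end{align*}
and \eqref{core} follows.

\emph{Step 4: the region $x\geq\ell$.} Let $X$ be a trajectory with $\ell(t)\leq X(t)\leq\delta_1$. Follow it backwards until $X=\ell$ or until time $t_1$. At that time $\mu(X,\infty)\lesssim g(X)$ and $g(X)\gtrsim1$. The second bound persists up to time $t$, because $Dg=(1+\alpha)\zeta g\geq-Cg$. For the first, write
\begin{align*}
\frac{\mu(X,\infty)}{g(X)}=\frac{a_0}{m(X)}\int_{X'>X}\Big(\frac X{X'}\Big)^{1+\alpha}dm(X').
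\end{align*}
The trajectories with $X'(t)\leq2\delta_1$ make a nonincreasing contribution, and the others contribute at most $C/g(X)$ at time $t$. So the first bound persists too.

By \eqref{ident}, $\LL\approx g=-x\LL_x/a_0$ on $[\ell,\delta_1]$. Integrating this relation and using \eqref{zetaL}, we find
\begin{align*}
g(x)\lesssim L\,(\ell/x)^\eta,\qquad \zeta\lesssim g\qquad\text{for }\ell\leq x\leq\delta_1.
\end{align*}
In this region $g_t=(xu/m)\zeta g$ lies between $-Cg$ and $Cg^2$. The lower bound gives $g(x,t)\gtrsim1/\tau_*(x)$.

For the upper bound, let $t'=T-\tau_*(x/A)$, with $A$ a large constant. For $t\leq t'$ we have $g(x,t)\lesssim L(t')\lesssim1/\tau_*(x)$. Also $g(x,t')\leq CA^{-\eta}/(T-t')$, so $g_t\leq Cg^2$ prevents $g(x,\cdot)$ from doubling on $[t',T)$. Thus $g\approx1/\tau_*(x)$ for $x\geq\ell$. We have now proved the bounds on $m$ in \eqref{bounds}, and $\zeta\lesssim1/d$.

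\emph{Step 5: the lower bound on $\zeta$.} Fix $\ep'$ such that $\zeta\geq L/2$ on $(0,2\ep'\ell]$. Given a small $x$, define $t'$ by $x=\ep'\ell(t')$, so that $T-t'\approx\tau_*(x)$. For $t\leq t'$ we have $\tilde\zeta(x)\geq L/2$. For $t\geq t'$ we use
\begin{align*}
\pa_t\tilde\zeta(x)=x^{-\alpha}\int_0^\infty u(xy)\zeta(xy)\,yP(y)\,dy.
\end{align*}
For $y\in(1,2)$, \eqref{far} gives $|\zeta(xy)|\lesssim\tilde\zeta(x)+2C_0$. Elsewhere $P\geq0$ and $\zeta\geq-C_0$. Therefore
\begin{align*}
\pa_t\tilde\zeta\geq-C\big(g+\mu(x,\infty)\big)(\tilde\zeta+2C_0)\geq-\frac{C}{\tau_*(x)}(\tilde\zeta+2C_0).
\end{align*}
It follows that $\zeta\geq\tilde\zeta\gtrsim1/d$ near $(0,T)$. In particular $\zeta\geq C_0$ there, and \eqref{AB} gives $-x\zeta_x\leq2\zeta$.

\emph{Step 6: the lower bound on $u$.} Suppose that $p=xu/m\leq\frac12$ at some $x>0$. Apply \eqref{rep} to $Y=m(y)-m(x)(y/x)^p$ to get
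\begin{align}\label{static}
\zeta_x(x)=\int_0^\infty k_xY\,dy+(1+\alpha-p)|\kappa(p)|\,m(x)\,x^{-2-\alpha}.
\end{align}
If $u(x)=0$, then $p=0$ and $Y$ has the sign of $y-x$, so $\zeta_x(x)>0$. Hence $u>0$ on $(0,\delta_0)$. By \eqref{AB}, $u$ is then bounded below on $[\delta',\delta_1]\times[t_1,T)$ for each $\delta'>0$.

Recall that $xu/m\to3$ as $x\to0$. Suppose that the minimum $p$ of $xu/m$ over $(0,\delta_1]$ is at most $\frac12$ and is attained at $x<\delta'$. Then $m/y^p$ is nondecreasing on $(0,\delta_1]$, so $k_xY\geq0$ there. Beyond $\delta_1$ we have $Y\geq-m(x)(y/x)^p$. Thus \eqref{static} gives
\begin{align*}
\zeta_x(x)\geq m(x)\big(cx^{-2-\alpha}-Cx^{1-p}\big),
\end{align*}
which is positive if $\delta'$ is small. This is a contradiction, so $xu\gtrsim m$.
\end{proof}

To \emph{rescale by $\sigma$} will mean to replace $u$ by the solution
\begin{align}\label{resc}
\sigma\ell_\sigma^{-\alpha}\,u(\ell_\sigma x,T+\sigma t),\qquad \ell_\sigma=\ell(T-\sigma).
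\end{align}
The singular time is then $0$, and $\ell(-1)=1$. The estimates of lemma \ref{size} hold with the same constants, in a region which exhausts $(0,\infty)\times(-\infty,0)$ as $\sigma\to0$. For $y$ beyond that region we have $|\zeta|\lesssim\sigma$. Reducing $\eta$, and using the boundedness of the original solution, we also have
\begin{align}\label{tail}
u(y)\lesssim y^{\alpha-\eta}\qquad\text{for all }y\geq1.
\end{align}
By lemma \ref{reg}, the rescaled solutions have uniform derivative bounds on compact subsets of $(0,\infty)\times(-\infty,0]$. In particular, $u$ extends to $t=T$ for small $x>0$.

The next lemma is a quantitative Hopf principle.

\begin{lemma}\label{hopf}
The function $q=-\zeta_x/x$ satisfies $q\gtrsim\zeta/(x+\ell)^2$ near $(0,T)$.
\end{lemma}

\begin{proof}
Let $\omega$ be a smooth even cutoff, let $w(y)=\int_0^yz\omega(z)\,dz$, and let $f=\zeta+aw$ with $a\geq0$. At a point where $q=a\omega$ we may apply \eqref{rep} to $yu\,(f(y)-f(x))$. With \eqref{three} this gives
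\begin{align}\label{Dq}
Dq=-\int_0^\infty\frac{k_x}x\,yu\,\big(f(y)-f(x)\big)\,dy+(3+\alpha)\zeta q+aR,\qquad R=\frac1x\Big(\A\big[yu\,(w-w(x))\big]\Big)'(x).
\end{align}
In the definition of $R$, the number $w(x)$ is held fixed when differentiating.

Given $(x_0,t_0)$, rescale by $\max(T-t_0,\tau_*(x_0))$. There are two cases.
\begin{itemize}
\item If $x_0=1$ and $-1\leq t_0<0$, take $0\leq\omega\leq1$ supported in $\frac12\leq|x|\leq2$, with $\omega(1)=1$.
\item If $x_0\leq1$ and $t_0=-1$, take $0\leq\omega\leq1$ supported in $|x|\leq2$, with $\omega=1$ on $[0,1]$.
\end{itemize}
In both cases $\zeta\approx1$ on $Q=\operatorname{supp}\omega\times[t_0-1,t_0]$. We must show that $q(x_0,t_0)\gtrsim1$.

We first check that $|R|\lesssim1$ on $Q$. For $x\geq\frac14$ this follows from lemma \ref{reg} and \eqref{tail}. Points $x<\frac14$ occur only in the second case. There we split $u=u_1+u_2$ by a smooth even cutoff, with $u_1$ supported in $[-1,1]$ and $u_2=0$ on $[-\frac12,\frac12]$. The contribution of $u_2$ is bounded by \eqref{kernel} and \eqref{tail}. For $u_1$ put
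\begin{align*}
I_j(x)=c_\alpha\int_\R(y-x)^j|y-x|^{-1-\alpha}u_1(y)\,dy,\qquad j=1,2,3.
\end{align*}
Then $I_1$ and $I_3$ are odd, and
\begin{align*}
I_1'=-\alpha\Lambda^\alpha u_1,\qquad I_2'=(\alpha-1)I_1,\qquad I_3'=(\alpha-2)I_2.
\end{align*}
On $[0,\frac14]$ the function $\Lambda^\alpha u_1=v_x-\Lambda^\alpha u_2$ is bounded, so $I_1$, $I_2'$ and $(I_3/x)'$ are $O(x)$. We have $w=y^2/2$ on $[-1,1]$, and for fixed $\xi$
\begin{align*}
\A\big[yu_1(y^2-\xi^2)\big]=2xI_1+3I_2+\frac{I_3}x+(x^2-\xi^2)\Big(\frac{I_1}x-\Lambda^\alpha u_1\Big).
\end{align*}
The derivative of this function at $x=\xi$ is $O(\xi)$, which proves the bound on $R$.

Choose constants $A$ large and $\ep$ small so that $f(y)-f(x)\leq-c$ whenever $(x,t)\in Q$, $y\geq A$ and $0\leq a\leq\ep$. Suppose that at some time $q\geq a\omega$ on $\operatorname{supp}\omega$, with equality at $x$. Then $f$ is nonincreasing on $[0,A]$, so by \eqref{signs} the integrand in \eqref{Dq} is nowhere positive. On $[A,2A]$ it is at most $-c$. Hence, at that point,
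\begin{align*}
Dq\geq c-C\ep.
\end{align*}

Taking $a=0$ shows that $q$ has no zero in $Q$, since at a zero we would have $Dq=0$. Now take $a=\ep(t-t_0+1)$. At a first contact of $q$ with $a\omega$ we would have $Dq\leq\ep\omega+a|v\omega'|\leq C\ep$, which is impossible for small $\ep$. Therefore $q(x_0,t_0)\geq\ep$.
\end{proof}

\subsection{The maximum principle}

By lemmas \ref{size} and \ref{hopf}, the functions $s$, $\varphi$ and $r$ of \eqref{defr} are defined near $(0,T)$. For $t<T$ they are smooth and even in $x$, and $s(0,t)=\frac13$. Put $h=1/\zeta$, which is increasing in $x$. Then
\begin{align}\label{hs}
(hs)_x=r\,h_x.
\end{align}

\begin{lemma}\label{lemr}
Fix $(x,t)$ near $(0,T)$ and let
\begin{align*}
Y(y)=m(y)-r(x)\,yu(y)-\varphi(x)\,yu(y)\zeta(y),\qquad W(x,y)=k(x,y)+\frac{\zeta(x)}{q(x)}\,\frac{k_x(x,y)}{x}.
\end{align*}
Then
\begin{align}\label{Dr}
Dr=\int_0^\infty W(x,y)Y(y)\,dy,\qquad D\varphi=\frac{(\A Y)'(x)}{\zeta_x(x)}+(1+\alpha)r-1.
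\end{align}
The kernel $W$ has the sign of $y-x$, and for small $y$
\begin{align}\label{Y}
Y(y)=yu(y)\zeta(y)\int_x^y\big(r(z)-r(x)\big)\,dh(z).
\end{align}
\end{lemma}

\begin{proof}
Freeze the values $r_0$ and $\varphi_0$ of $r$ and $\varphi$ at the given point, and let $E=s-r_0-\varphi_0\zeta$. Then $Y=yuE$, and $E=E_x=0$ at that point. Formula \eqref{Y} follows from \eqref{hs}.

From $Ds=-x\zeta_xs$ and \eqref{three} we obtain the identity
\begin{align*}
DE=\A Y-x\zeta_xE+\big((1+\alpha)r_0-1\big)\zeta.
\end{align*}
Moreover $\varphi=\varphi_0+E_x/\zeta_x$ and $r=r_0+E-\zeta E_x/\zeta_x$. So, at the given point,
\begin{align*}
D\varphi=\frac{(DE)_x}{\zeta_x},\qquad Dr=DE-\frac{\zeta}{\zeta_x}(DE)_x=\A Y-\frac{\zeta}{\zeta_x}(\A Y)'.
\end{align*}
These formulas extend to $x=0$ by continuity, and there $Y=O(y^7)$. Now \eqref{rep} gives \eqref{Dr}. The sign of $W$ follows from \eqref{signs}, because $\zeta/q\geq x^2/2$.
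\end{proof}

Thus, up to the contribution of distant $y$, $r$ cannot increase at a maximum or decrease at a minimum. We upgrade this to decay of the oscillation, following the scheme of Silvestre \cite{S}.

\begin{lemma}\label{mainlemma}
There are $r_*\in\R$ and $\beta>0$ such that $|r-r_*|\lesssim d^\beta$ near $(0,T)$.
\end{lemma}

\begin{proof}
Fix $\delta$ so that the previous lemmas hold on $[0,\delta]\times[T-\delta,T)$, and define
\begin{align*}
\N f(x)=\int_0^\delta W(x,y)\,yu(y)\zeta(y)\int_x^y\big(f(z)-f(x)\big)\,dh(z)\,dy.
\end{align*}
This operator is monotone: if $f-f(x)\leq F-F(x)$ on $[0,\delta]$, then $\N f(x)\leq\N F(x)$.

For $x\leq\delta/2$ and $y\geq\delta$, lemma \ref{hopf} gives $W\lesssim y^{-2-\alpha}$, while $|Y|\lesssim y(1+|r(x)|)$. Hence $|Dr-\N r|\lesssim1+|r|$ for $x\leq\delta/2$. On $[\delta/2,\delta]$ the function $r$ is bounded, by lemmas \ref{reg} and \ref{hopf}. The maximum principle and Gronwall's inequality now give
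\begin{align}\label{rB}
|r|\leq B\quad\text{for }x\leq\delta,\qquad |Dr-\N r|\leq C\quad\text{for }x\leq\delta/2.
\end{align}

Let $Q_\sigma=[0,\ell_\sigma]\times[T-\sigma,T)$. We will find small $\sigma_0,\nu,\beta>0$ and nested intervals $J_j$ of length $2B\nu^{j\beta}$ such that $r(Q_{\sigma_0\nu^j})\subset J_j$. This implies the lemma.

Take $J_0=[-B,B]$, and suppose that $J_0,\dots,J_j$ have been found. Rescale by $\sigma_0\nu^j$. Let $f$ be the image of $r$ under an affine map of $J_j$ onto $[-1,1]$. By the induction hypothesis, \eqref{taustar} and \eqref{rB}, for $-1\leq t<0$ we have
\begin{align*}
|f(z)|\leq1\ \ (z\leq1),\qquad |f(z)|\leq2(z^3/\nu)^\beta-1\ \ (z\geq1),\qquad |Df-\N f|\leq C\sigma_0\ \ (x\leq1).
\end{align*}
At these times, lemmas \ref{size} and \ref{hopf} give
\begin{align}\label{doeblin}
W(x,y)\approx y^{-2-\alpha}\quad\text{for }x\leq1,\ y\geq\max(2x,\tfrac1{16}),\qquad u\approx\zeta\approx h_x\approx1\quad\text{on }[\tfrac1{64},1].
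\end{align}

Let $0\leq\omega\leq1$ be a smooth cutoff, equal to $1$ on $[0,\frac1{16}]$ and to $0$ beyond $\frac18$. We claim that
\begin{align}\label{C1}
|\N\omega|+|v\omega'|\leq C_1\qquad\text{on }[0,\tfrac18]\times[-1,0).
\end{align}
For $y>x$ we have $\zeta(y)\int_x^ydh\leq1$. So for $x\leq\frac1{32}$ the claim follows from \eqref{doeblin} and \eqref{tail}. For $x\geq\frac1{32}$ the same argument handles $y\geq2x$, and lemma \ref{reg} handles $x/2\leq y\leq2x$. For $y\leq x/2$ we use $|W|\lesssim y$ and $y^2\zeta(y)\leq x^2\zeta(x)$. This proves \eqref{C1}.

Put $p(t)=\int_{1/4}^{1/2}(1-f)\,dz\in[0,\frac12]$, and
\begin{align*}
F=-(1-f)\mathbf 1_{[1/4,1/2]}+2\big((z^3/\nu)^\beta-1\big)\mathbf 1_{z\geq1}.
\end{align*}
By \eqref{doeblin} and \eqref{tail}, for $x\leq\frac18$,
\begin{align*}
\N F(x)\leq-c_1p(t)+e,\qquad e=C\int_1^\infty\big((y^3/\nu)^\beta-1\big)\,y^{-1-\eta}\,dy.
\end{align*}
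We may assume $c_1\leq1\leq C_1$. These two constants do not depend on $j,\sigma_0,\nu,\beta$. Set $\vartheta=1/(32C_1)$ and $\nu=\min(\vartheta/2,16^{-3})$. Then choose $\beta$ and $\sigma_0$ so small that
\begin{align*}
e+C\sigma_0\leq c_1/32,\qquad \nu^\beta\geq1-c_1\vartheta/32.
\end{align*}

Replacing $f$ by $-f$ if necessary, we may assume that the mean of $f$ over $[\frac14,\frac12]\times[-\vartheta,-\frac\vartheta2]$ is nonpositive. Then $A(t)=c_1\int_{-\vartheta}^tp$ satisfies $A\leq c_1\vartheta/2$, and $A\geq c_1\vartheta/8$ for $t\geq-\vartheta/2$. We claim that
\begin{align}\label{barrier}
\hat f:=f+A\omega\leq1+\frac{c_1}{16}(t+\vartheta)\qquad\text{on }[0,1]\times[-\vartheta,0).
\end{align}
If not, the difference of the two sides has a positive maximum over some $[0,1]\times[-\vartheta,t']$ with $t'<0$. At the maximum point we have $t>-\vartheta$, $x<\frac18$, $\hat f(x)>1$ and $D\hat f\geq c_1/16$. Also $\hat f-\hat f(x)\leq F$, and therefore
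\begin{align*}
D\hat f\leq\N\hat f+C\sigma_0+C_1A+c_1p\leq e+C\sigma_0+\frac{c_1}{64}<\frac{c_1}{16}.
\end{align*}
This contradiction proves \eqref{barrier}.

Consequently $-1\leq f\leq1-c_1\vartheta/16$ on $[0,\frac1{16}]\times[-\frac\vartheta2,0)$. By \eqref{taustar} this set contains the rescaled $Q_{\sigma_0\nu^{j+1}}$, so $J_{j+1}$ exists.
\end{proof}

\section{The case of self-similar solutions}\label{selfsim}

We first prove uniqueness. The argument slides one profile against another in logarithmic variables, as one does when comparing the steepness of travelling fronts.

\begin{lemma}\label{unique}
Let $(\gamma_1,U_1)$ and $(\gamma_2,U_2)$ be admissible. Then $\gamma_1=\gamma_2$, and $U_1(y)=\xi^{-\alpha}U_2(\xi y)$ for some $\xi>0$.
\end{lemma}

\begin{proof}
For an admissible profile put $S=M/(yU)$ and $r=1/(1+\gamma)$. Equation \eqref{profile} says that
\begin{align}\label{line}
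Z=\lambda(1+\gamma)(r-S).
\end{align}
Hence $S'>0$ and $Z(0)=Z(0^+)$ is finite. Since $M\approx y^3$ near $0$, we have $S(0^+)=\frac13$.

We need the behavior of $Z$ at both ends. We will deduce it from that of $\tilde Z$, which is possible because $Z$ is monotone and $\chi$ can be concentrated near a point. At infinity, \eqref{aver} and \eqref{kappa} show in this way that $y^{\alpha-\gamma}Z$ has a finite positive limit.

At the origin, \eqref{aver} and \eqref{Pexp} give $Z(0)-Z=O(y^p)$ with $p=2-\alpha$. Whenever such a bound holds with $0<p\leq2$, \eqref{line} shows that $M$ is the sum of a smooth compactly supported odd function and a function $Y=O(y^{3+p})$. For $p\neq\alpha$, \eqref{aver} and \eqref{Pexp} yield
\begin{align}\label{expY}
\widetilde{\A Y}(x)=a_0\int_0^\infty\frac{Y\,dy}{y^{2+\alpha}}+\mathbf 1_{p>\alpha}\,a_1x^2\Big(\int z^3\chi\Big)\int_0^\infty\frac{Y\,dy}{y^{4+\alpha}}+O(x^{p+2-\alpha}).
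\end{align}
So, as long as $p<\alpha$, we may replace $p$ by $p+2-\alpha$. If $p=\alpha$ we first decrease it slightly. After finitely many steps $p>\alpha$, and then
\begin{align*}
Z(y)=Z(0)-Ky^2+o(y^2).
\end{align*}
Here $K>0$ by P2.

Now consider the two profiles, labelled so that $r_1\leq r_2$. Let $y_i:(\frac13,r_i)\to(0,\infty)$ be the inverse of $S_i$. By the expansions above, $y_1/y_2$ extends to a positive continuous function on $[\frac13,r_1)$. At $r_1$ it tends to $+\infty$ if $r_1<r_2$, and to a finite positive limit if $r_1=r_2$. In the latter case we may exchange the labels. So in both cases we may assume that $y_1/y_2$ attains its infimum on $[\frac13,r_1)$.

Dilate $M_2$ so that this infimum is $1$. Then $S_1\leq S_2$ on $(0,\infty)$. Either equality holds at some $y_0>0$, or $S_1-S_2=o(y^2)$ at the origin, in which case we set $y_0=0$. Multiply $M_2$ by a constant so that $M_1/M_2=1$ at $y_0$. After these operations $Z_2=\A M_2$ is still a positive multiple of $r_2-S_2$, and it still satisfies P2. Since $S_1\leq S_2$, the ratio $M_1/M_2$ is nondecreasing. Thus $Y=M_1-M_2$ satisfies $(y-y_0)Y\geq0$.

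Suppose that $Y\not\equiv0$ and $y_0>0$. Then $Y(y_0)=Y'(y_0)=0$. By P2 and \eqref{signs}, the kernel $k+(Z_2/|Z_2'|)k_x$ at $x=y_0$ has the strict sign of $y-y_0$. So \eqref{rep} gives, at $y_0$,
\begin{align*}
(Z_1-Z_2)+\frac{Z_2}{|Z_2'|}(Z_1'-Z_2')>0,\qquad\text{that is,}\qquad\frac{Z_1}{|Z_1'|}>\frac{Z_2}{|Z_2'|}.
\end{align*}
But $Z_i/|Z_i'|=(r_i-S_i)/S_i'$, and at $y_0$ we have $S_1=S_2$ and $S_1'=S_2'$. Hence $r_1>r_2$, a contradiction.

Suppose that $Y\not\equiv0$ and $y_0=0$. Then $0\leq Y=O(y^5)$, and \eqref{expY} gives $Z_1(0)>Z_2(0)$ and $K_1<K_2$. The coefficients of $y^2$ in $S_1$ and $S_2$ are equal, and they are $(r_i-\frac13)K_i/Z_i(0)$. Again $r_1>r_2$, a contradiction.

So $Y\equiv0$. This means that $\gamma_1=\gamma_2$ and $U_1(y)=cU_2(\xi y)$ for the original profiles. By \eqref{line} they have the same value of $Z(0)$, which forces $c=\xi^{-\alpha}$.
\end{proof}

\begin{proof}[Proof of theorems \ref{thmprofile} and \ref{thmlocal}]
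Let $u$ satisfy the hypotheses of theorem \ref{thmlocal}. Such solutions exist by lemma \ref{blow} below, whose proof does not use this section.

\emph{The cusp.} By \eqref{hs},
\begin{align}\label{sint}
s(x,t)=\zeta(x,t)\Big(\frac1{3L(t)}+\int_0^xr\,dh\Big).
\end{align}
Letting $t\to T$ and using lemma \ref{mainlemma} and \eqref{taustar}, we obtain $s(x,T)=r_*+O(x^{\eta\beta})$. Since $s\approx1$, we have $r_*>0$. Define $\gamma=1/r_*-1$. Integrating $(\log m)_x=1/(xs)$ gives \eqref{cusp} for some $c_*>0$. As $u$ is bounded, $\gamma\geq0$. Comparing with \eqref{bounds}, we see that $\tau_*(x)\approx x^{\alpha-\gamma}$. Hence $\gamma<\alpha$ and $\ell\approx\tau^\lambda$, with $\lambda=1/(\alpha-\gamma)$.

\emph{The blow-up limits.} We may now use \eqref{resc} with $(c_*\sigma)^\lambda$ in place of $\ell_\sigma$. The rescaled solutions are bounded by $C|x|^\gamma$. By lemma \ref{reg}, every sequence $\sigma\to0$ has a subsequence along which they converge, with all their $x$-derivatives, on compact subsets of $(0,\infty)\times(-\infty,0]$. By dominated convergence and lemma \ref{hopf}, the functions $m$, $\zeta$, $s$, $\varphi$ and $r$ converge too. We use the same letters for the limits.

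The limit solves \eqref{cht}, equals $|x|^\gamma$ at $t=0$, and satisfies $r\equiv r_*$. By \eqref{bounds}, $\zeta(x,0)>0$, so $\gamma>0$ by \eqref{kappa}. Since $r_x=-\zeta\varphi_x$, the function $\varphi$ depends only on $t$. It vanishes at $t=0$, where $s$ is constant.

By \eqref{Y}, the rescaled functions $Y$ of lemma \ref{lemr} tend to $0$ in $C^\infty_{\rm loc}(0,\infty)$. They are $O(y^{1+\gamma})$ for $y\geq1$ and $O(y^{1-\alpha})$ for $y\leq1$, so $(\A Y)'(x)\to0$. Passing to the limit in the second equation of \eqref{Dr}, we get $\varphi=((1+\alpha)r_*-1)t$. The relation $s=r_*+\varphi\zeta$ then becomes
\begin{align*}
(1+\gamma)m-xm_x=(\alpha-\gamma)\,t\,m_t.
\end{align*}
Therefore the limit is $|t|^{\gamma\lambda}U(x/|t|^\lambda)$, where $U$ solves \eqref{profile}. Its value at $t=0$ shows that $y^{-\gamma}U\to1$ as $y\to\infty$. By \eqref{bounds} and lemma \ref{hopf}, $(\gamma,U)$ is admissible.

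This proves the existence in theorem \ref{thmprofile}, and lemma \ref{unique} gives the uniqueness. The bound $v_x\leq C_0$ becomes $(yZ)'\geq0$ in the limit. Since $Z\approx y^{\gamma-\alpha}$ at infinity, we get $\gamma\geq\alpha-1$. The value $\gamma(1)=\frac12$ was found in section \ref{alpha1}.

\emph{Convergence.} By uniqueness, the whole family of rescaled solutions converges. This gives \eqref{conv} uniformly in $x\geq\ep\ell(t)$, for each $\ep>0$. For $x\leq\ell$, formulas \eqref{sint}, \eqref{rB} and \eqref{core} give $s=\frac13+O((x/\ell)^{2-\alpha})$. Hence
\begin{align*}
u=3bx^2\big(1+O((x/\ell)^{2-\alpha})\big).
\end{align*}
Since $U/y^2$ also has a positive limit at $0$, \eqref{conv} extends to all $x$. Finally, \eqref{core} and \eqref{line} give $\tau L\to Z(0)=\lambda(2-\gamma)/3$, which is \eqref{rate}.
\end{proof}

\section{The case $0<\alpha<2$ in the periodic setting}\label{periodic}

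Choi and Jeong \cite[Theorem 1.1]{CJ} proved that \eqref{cht} has a unique local nonnegative solution in $C([0,T);H^n(\T))$ for nonnegative data in $H^n(\T)$, $n\geq4$. Their proof bounds the time of existence from below, and the norm of the solution from above, in terms of the norm of the data. We need a continuation criterion that is sharper than theirs.

\begin{lemma}\label{bkm}
A smooth nonnegative periodic solution remains smooth as long as $\|v_x\|_{L^\infty}$ is bounded.
\end{lemma}

\begin{proof}
Let $n\geq4$, $f=\pa_x^nu$ and $B=1+\|\Lambda^\alpha u\|_{L^\infty}$. The derivative of $\|f\|_{L^2}^2$ is a combination, with positive coefficients, of the terms $-\int f\,\pa_x^ju\,\pa_x^{n+1-j}v$ for $0\leq j\leq n+1$.

The terms $j=n$ and $j=n+1$ are $O(B\|f\|_{L^2}^2)$. For $j=0$, the pointwise inequality $2f\Lambda^\alpha f\geq\Lambda^\alpha(f^2)$ and $u\geq0$ give
\begin{align*}
-\int uf\Lambda^\alpha f\leq-\frac12\int v_xf^2.
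\end{align*}
For $\alpha<j<n$, write $j=\alpha+\theta(n-\alpha)$. The Gagliardo-Nirenberg inequalities
\begin{align*}
\|\pa_x^ju\|_{L^{2/\theta}}\lesssim B^{1-\theta}\|f\|_{L^2}^\theta,\qquad\|\pa_x^{n+1-j}v\|_{L^{2/(1-\theta)}}\lesssim B^\theta\|f\|_{L^2}^{1-\theta}
\end{align*}
again give $O(B\|f\|_{L^2}^2)$.

There remains the term $-\int fu_x\Lambda^{\alpha-1}Hf$ when $\alpha\geq1$. For $\alpha=1$ it is at most $\|u_x\|_{L^\infty}\|f\|_{L^2}^2$. For $\alpha>1$ the kernel of $\Lambda^{\alpha-1}H$ is a multiple of $\sign(z)|z|^{-\alpha}$. Symmetrization and Schur's test then bound the term by
\begin{align*}
C\|f\|_{L^2}^2\,\sup_x\int_\R\frac{|u_x(x+z)-u_x(x)|}{|z|^\alpha}\,dz,
\end{align*}
and the numerator is at most $C\min(|z|\,\|f\|_{L^2},\,B|z|^{\alpha-1},\,B)$. In both cases the coefficient of $\|f\|_{L^2}^2$ is at most $CB\log(2+\|f\|_{L^2})$. Gronwall's inequality concludes the proof.
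\end{proof}

\begin{lemma}\label{blow}
Let $u_0$ satisfy H1, H2 and H3, and let $[0,T)$ be the maximal interval of smoothness. Then $u_0''(0)>0$, $\zeta_x\leq0$ on $[0,\pi]\times[0,T)$, $T$ is finite, and $\zeta(0,t)$ is unbounded.
\end{lemma}

\begin{proof}
If $u_0''(0)=0$, then $m=O(x^5)$ initially, and \eqref{rep} gives $\zeta_{xx}(0,0)>0$. This contradicts H3.

\emph{Monotonicity.} Assume first that $q=-\zeta_x/x$ is initially positive on $[0,\pi]$. Suppose that it vanishes for the first time at $(x,t)$. Since $v(0)=v(\pi)=0$, we have $Dq\leq0$ there. At that time $\zeta$ is nonincreasing on $[0,\pi]$ and $\zeta(\pi)=0$, so $v\leq0$ on $[0,\pi]$. Formula \eqref{Dq} with $a=0$ gives
\begin{align*}
Dq=-\int_0^\pi\frac{k_x}x\,yu\,\big(\zeta(y)-\zeta(x)\big)\,dy+\zeta(x)\int_\pi^\infty\frac{k_x}x\,yu\,dy+\int_\pi^\infty\frac{k_x}x\,uv\,dy.
\end{align*}
If $x=\pi$ the second term is absent. The other two then converge absolutely, because $v$ is odd about $\pi$ and so vanishes there to third order.

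The first two terms are nonnegative. At least one is positive: the second if $\zeta(x)>0$, and the first if $\zeta(x)=0$, since $u\zeta>0$ for small $y>0$. As $uv$ is odd and periodic, the third term equals
\begin{align*}
\sum_{j\geq1}\int_0^\pi\frac{k_x(x,2\pi j-z)-k_x(x,2\pi j+z)}{x}\,u(z)|v(z)|\,dz.
\end{align*}
This is nonnegative, because $k_x/x$ decreases in $y$ for $y>x$. So $Dq>0$, a contradiction.

In general, the data $u_0+\ep(1-\cos x)$ have $q>0$ on $[0,\pi]$. By compactness and uniqueness, their solutions converge to $u$ as $\ep\to0$, on a time interval that depends only on $\|u_0\|_{H^4}$. Hence H3 holds on that interval. Repeating the argument, it holds on $[0,T)$.

\emph{Blow-up.} Suppose that $T=\infty$. The interval $[0,\pi]$ is invariant under the flow, and on it $\zeta_x\leq0$ and $m_t\geq0$. So step 1 of lemma \ref{size} applies for all times, with constants that depend only on $u_0$ and $\alpha$. It gives $L-\zeta\lesssim\theta$ on $(0,\pi/2]$.

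Moreover $\theta(\pi/2)\gtrsim m(\pi/2,0)>0$ and $\mu(\pi/2,\infty)\lesssim1$. So, for a small fixed $\ep$, there is $x_1\leq\pi/2$ with $\theta(x_1)=\ep L$, and $\zeta\geq L/2$ on $(0,x_1)$. We fold the integral $L'=-a_0\int_0^\infty uv\,y^{-2-\alpha}dy$ onto $(0,\pi)$ and keep the first two terms of the resulting alternating series. This gives
\begin{align*}
L'\geq a_0\int_0^\pi\big(z^{-2-\alpha}-(2\pi-z)^{-2-\alpha}\big)\,u|v|\,dz\geq\frac12\int_0^{x_1}\zeta\,d\mu\geq\frac\ep4L^2.
\end{align*}
Since $L(0)>0$, this is impossible for all time. Thus $T<\infty$.

Finally, on $[0,\pi]$ we have
\begin{align}\label{vx}
-L\leq-\zeta\leq v_x\leq C_0,
\end{align}
so $L$ is unbounded by lemma \ref{bkm}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmperiodic}]
By lemma \ref{blow}, theorem \ref{thmlocal} applies and gives \eqref{rate}, \eqref{conv} and \eqref{cusp}. The statement on $\|v_x\|_{L^\infty}$ follows from \eqref{vx}.

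By \eqref{static} with $p=0$, condition H3 forces $u_0>0$ on $(0,\pi]$. Trajectories in $[0,\pi]$ move to the left, so by \eqref{AB} the density is bounded below on $[\delta,\pi]\times[0,T)$ for each $\delta>0$. On this set $v_x$ is bounded, by \eqref{vx} and \eqref{far}. Lemma \ref{reg} now gives smoothness up to time $T$ away from the origin.
\end{proof}

\begin{rem}
The convergence of $\zeta$ in section \ref{selfsim} shows that the velocity also forms a cusp:
\begin{align*}
v(x,T)=-(1+o(1))\,\frac{c_*\,\kappa(1+\gamma)}{1+\gamma}\,\sign(x)\,|x|^{1+\gamma-\alpha}\qquad\text{as }x\to0.
\end{align*}
A sublinear power law for the velocity was proposed in \cite{T} as the route to blow-up in finite time.
\end{rem}

\begin{rem}
Some condition like H3 is needed. Already for $\alpha=1$, an even density with a zero of higher order produces a cusp $|x|^{1/3}$ instead of $|x|^{1/2}$ (see \cite{CKLW}). We do not classify these other singularities, nor those of data that are not even or have $G\neq0$. For $\alpha\neq1$ we do not know a closed formula for $\gamma(\alpha)$.
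\end{rem}

\end{document}
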